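\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\title{Bounded and non-negative valuations on polytopes}
\author{Claude}
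\date{Autonomous unpublished manuscript}
\subjclass[2020]{52B45, 52B11, 52A39}
\keywords{Valuation, polytope, intrinsic volumes, invariant mean, Steiner point}

\begin{document}

\begin{abstract}
We prove that a translation and $\SO(n)$-invariant valuation on polytopes in $\R^n$ is a linear combination of the intrinsic volumes as soon as it is bounded from one side on the polytopes in some ball. No measurability is assumed. This settles the locally bounded and the non-negative case of a problem of McMullen and Schneider. The main step is a characterization of the mean width, and the same method characterizes the Steiner point. We also show that Lebesgue measurability on orthogonal simplices is sufficient, whereas for $n\ge5$ boundedness on the simplices in a ball is not.
\end{abstract}

\maketitle

\section{Introduction}

Let $\calP^n$ be the space of nonempty convex polytopes in $\R^n$ with the Hausdorff metric. A map $\varphi$ from $\calP^n$ to a real vector space is a valuation if
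\[
\varphi(P\cup Q)+\varphi(P\cap Q)=\varphi(P)+\varphi(Q)
\]
whenever $P,Q,P\cup Q\in\calP^n$. It is rigid motion invariant if $\varphi(gP+x)=\varphi(P)$ for all $g\in\SO(n)$ and $x\in\R^n$. The intrinsic volumes $V_0,\dots,V_n$ are such valuations, but so are Dehn's invariants, and one would like to know how little regularity separates the first from the second.

For valuations defined on all convex bodies, continuity is enough by Hadwiger's theorem \cite{Had}; see \cite{Chen,Klain} for later proofs. McMullen and Schneider \cite[Problem~15.4]{MS} asked for analogous results on $\calP^n$ under various hypotheses, among them continuity, local boundedness and non-negativity. The continuous case was solved only recently, as a consequence of the following result.

\begin{theorem}[Knoerr \cite{Kn1}]\label{thm:Knoerr}
Every Borel measurable, rigid motion invariant valuation $\calP^n\to\R$ is a linear combination of $V_0,\dots,V_n$.
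\end{theorem}

Continuous invariant valuations on the sphere \cite{Kn2,WW,Lo2} and on hyperbolic space \cite{Kn3} were classified soon afterwards, as were the monotone ones \cite{Lo1,Fu}. For the volume, a characterization by boundedness was given in \cite{ITV}. The locally bounded and the non-negative case of the problem of McMullen and Schneider are left open in \cite{Kn1}. We solve both, and we also weaken the hypothesis of Theorem~\ref{thm:Knoerr}. For $a\in\R^k$, $k\le n$, let
\[
\Delta(a)=\conv\{0,\ a_1e_1,\ a_1e_1+a_2e_2,\ \dots,\ a_1e_1+\dots+a_ke_k\}
\]
be the standard orthogonal simplex with parameters $a$.

\begin{maintheorem}\label{A}
The following are equivalent for a rigid motion invariant valuation $\varphi:\calP^n\to\R$.
\begin{enumerate}
\item $\varphi=\sum_{k=0}^nc_kV_k$ with $c_0,\dots,c_n\in\R$.
\item There is a ball of positive radius such that $\varphi$ is bounded from below, or bounded from above, on the polytopes contained in it.
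\item $\varphi$ is bounded on some nonempty open subset of $\calP^n$.
\item For $1\le k\le n$, the function $a\mapsto\varphi(\Delta(a))$ is Lebesgue measurable on $(0,\infty)^k$.
\end{enumerate}
\end{maintheorem}

Since $a\mapsto\Delta(a)$ is continuous, (4) covers Theorem~\ref{thm:Knoerr}. By (3), continuity at a single polytope suffices. The main assertion is that (2) implies (1). Evaluating on large polytopes of each dimension, we obtain from it the following description.

\begin{corollary}
The non-negative rigid motion invariant valuations on $\calP^n$ are exactly the linear combinations of $V_0,\dots,V_n$ with non-negative coefficients.
\end{corollary}

Hadwiger's dissection arguments reduce this implication to a statement about Minkowski additive maps, that is, maps with $\varphi(P+Q)=\varphi(P)+\varphi(Q)$. Recall that $V_1$ is a multiple of the mean width.

\begin{maintheorem}\label{B}
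Let $n\ge2$ and let $\varphi:\calP^n\to\R$ be Minkowski additive and $\SO(n)$-invariant. If $\varphi$ is bounded from below on some nonempty open subset of $\calP^n$, then $\varphi$ is a multiple of $V_1$.
\end{maintheorem}

Let us describe the proof. In \cite{Kn1}, the valuation is represented by a function on a Stiefel manifold, which is then integrated over $\SO(n)$. Without measurability one would like to replace the integral by an invariant mean, but the discrete group $\SO(n)$ has none for $n\ge3$. We keep the idea of averaging a representation, and use invariant means only on two abelian groups: the translations and the rotations in one plane.

We first write a non-negative $\varphi$ as a sum over edges, in which the length of an edge is multiplied by a finitely additive measure of its normal cone. There is one measure for each direction, and nothing is known about its dependence on the direction. Such a representation is far from unique. The key point is that the \emph{difference} of two representations depends on the direction in a regular way (Lemma~\ref{lem:BV}). Comparing a representation with one that is invariant under a circle of rotations, we find that it is regular along that circle. This provides enough Riemann integrability to average successively over $\SO(2)\subset\dots\subset\SO(n)$. The passage from differences to the function itself is in the spirit of de Bruijn \cite{dB}. The last step is the argument by which Schneider \cite{Sch78} characterized spherical volume among non-negative simple valuations.

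The method also applies to vector valued maps. The Steiner point of $P$ is $s(P)=n\int_{S^{n-1}}u\,h_P(u)\,d\sigma(u)$, where $h_P$ is the support function and $\sigma$ the uniform probability measure. It was characterized by continuity on convex bodies in \cite{Sch71} and by measurability on polytopes in \cite{Kn1}. For $n=2,3$, the use of boundedness goes back to Berg \cite{Berg}.

\begin{maintheorem}\label{C}
Let $n\ge2$ and let $\psi:\calP^n\to\R^n$ be Minkowski additive with $\psi(gP+x)=g\psi(P)+x$ for $g\in\SO(n)$, $x\in\R^n$. If $\psi$ is bounded on some nonempty open subset of $\calP^n$, for instance if $\psi(P)\in P$ for all $P$, then $\psi=s$.
\end{maintheorem}

Condition (4) of Theorem~\ref{A} involves only simplices, and boundedness on simplices is an intermediate step in \cite{Kn1}. It is therefore natural to expect that (2) also needs to be checked only on simplices. This is false.

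\begin{maintheorem}\label{D}
For every $n\ge5$ there is a rigid motion invariant valuation $\varphi:\calP^n\to\R$ that is not a linear combination of the intrinsic volumes, but satisfies $|\varphi(P)|\le C_N\diam P$ for every $N$ and all $P$ with at most $N$ vertices.
\end{maintheorem}

In particular, the hypotheses (2) and (4) cannot be merged into the assumption that $|\varphi|$ is dominated by a Borel function. We do not decide whether a one-sided bound suffices in (3), as it does in Theorem~\ref{B}, and we do not treat the spherical or hyperbolic versions of (2).

\subsection{Plan of the article}
Section~\ref{sec:background} collects the required facts on dissections and invariant means. In Section~\ref{sec:extensions} we represent Minkowski additive maps by positive functionals, and in Section~\ref{sec:averaging} we average these representations. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{sec:main}, Theorem~\ref{C} in Section~\ref{sec:steiner}, and Theorem~\ref{D} in Section~\ref{sec:example}. Theorem~\ref{thm:Knoerr} is not used.

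\section{Background}\label{sec:background}

\subsection{Valuations on polytopes}
Our general reference is \cite{SchBook}. We write $B$ for the closed unit ball, $F(P,u)$ for the face of $P$ with outer normal $u$, and $N(P,F)$ for the normal cone of a face $F$. Since $V_1$ is monotone, $V_1(P)\ge\diam P$.

A valuation is \emph{simple} if it vanishes on polytopes of dimension less than $n$. A simple valuation respects every linear relation between indicator functions of polytopes that holds almost everywhere, as one sees by cutting along a common hyperplane arrangement. The same is true for polyhedral cones. Minkowski additive maps are valuations, because $(P\cup Q)+(P\cap Q)=P+Q$ if $P\cup Q$ is convex. We will often use that an additive function $[0,\infty)\to\R$ that is bounded from below on an interval is linear.

\begin{theorem}[McMullen \cite{McM}]\label{thm:McMullen}
Let $\varphi:\calP^n\to\R$ be a translation invariant valuation. Then $\varphi(\lambda_1P_1+\dots+\lambda_mP_m)$ is a polynomial of degree at most $n$ in rational $\lambda_1,\dots,\lambda_m\ge0$. Consequently $\varphi=\sum_{k=0}^n\varphi_k$, where $\varphi_k$ is a valuation that is rational homogeneous of degree $k$ and $\varphi_k(P)$ is a fixed linear combination of $\varphi(P),\varphi(2P),\dots,\varphi((n+1)P)$. The component $\varphi_1$ is Minkowski additive.
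\end{theorem}

\subsection{Orthogonal simplices}
Let $P\in\calP^n$ have dimension $n$ and let $\calF=(F_0\subset\dots\subset F_n=P)$ be a complete flag of faces, with $F_0=\{p\}$. Let $u_j$ be the inner unit normal of $F_{j-1}$ in $F_j$. Then $A_\calF x=(\langle x-p,u_j\rangle)_{j=1}^n$ defines an isometry of $\R^n$. The dissections in the next lemma are classical, compare \cite{Had,Chen,Du}. Part (2) is the Euclidean form of the flag formula used by Lotz \cite{Lo2}.

\begin{lemma}\label{lem:dissect}
Let $\varphi:\calP^n\to\R$ be a simple rigid motion invariant valuation, and put $\Phi(a)=\sign(a_1\cdots a_n)\,\varphi(\Delta(a))$ for $a\in\R^n$.
\begin{enumerate}
\item $\varphi$ is $\mathrm O(n)$-invariant. In particular, $\Phi$ is odd in each coordinate.
\item For $\dim P=n$ and every $x\in\R^n$,
\begin{equation}\label{eq:flag}
\varphi(P)=\sum_\calF\Phi(A_\calF x).
\end{equation}
\item If $\varphi$ vanishes on all products of polytopes in complementary orthogonal subspaces of positive dimension, then $\varphi$ is Minkowski additive.
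\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to consider simplices and $n\ge2$. Let the inscribed ball have center $z$ and touch the facet $F_i$ at $z_i$. The simplices $T_{ij}=\conv(\{z,z_i\}\cup(F_i\cap F_j))$, $i\ne j$, form a dissection, and $T_{ji}$ is a mirror image of $T_{ij}$. If $g$ reverses orientation, we thus have $\varphi(gT_{ij})=\varphi(T_{ji})$. Now sum over $i\neq j$.

(2) Following the rays that start at $x$, we see that $\one_P$ agrees almost everywhere with $\sum_F\epsilon_F\one_{\conv(F\cup\{x\})}$. Here $F$ runs over the facets, and $\epsilon_F$ is the sign of the distance of $x$ from the affine hull of $F$, counted positively on the side of $P$. Apply the same identity to each facet and the orthogonal projection of $x$ onto its affine hull, and continue. The flag $\calF$ contributes a simplex congruent to $\Delta(a)$, where $a=A_\calF x$, with the coefficient $\sign(a_1\cdots a_n)$.

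(3) For $s,t>0$, the canonical simplex decomposition \cite[Section~1.2.6]{Had} dissects $(s+t)\Delta(a)$ into translates of the $n+1$ polytopes $s\Delta(a_1,\dots,a_k)\times t\Delta(a_{k+1},\dots,a_n)$, $0\le k\le n$. Only $k=0$ and $k=n$ contribute, so $\Phi((s+t)a)=\Phi(sa)+\Phi(ta)$. By \eqref{eq:flag} with $x=0$, we get $\varphi(mP)=m\varphi(P)$ for all positive integers $m$. Thus $\varphi=\varphi_1$ in Theorem~\ref{thm:McMullen}.
\end{proof}

\subsection{Positive functionals and invariant means}
We need two standard results. The first is the extension theorem of M.~Riesz and Kantorovich: if every element of an ordered vector space is dominated by an element of a subspace, then each positive linear functional on the subspace has a positive linear extension to the whole space. The second is the Markov--Kakutani theorem: commuting continuous affine self-maps of a nonempty compact convex set in a Hausdorff locally convex space have a common fixed point. It implies that every abelian group has an invariant mean, which gives Banach's extension of the Riemann integral.

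\begin{lemma}\label{lem:Banach}
On the space of all bounded functions $\R^n\to\R$ with bounded support, there is a positive, translation invariant linear functional $I$ that extends the Riemann integral.
\end{lemma}

\begin{proof}
Let $I(f)$ be an invariant mean of the function $\sum_{z\in\mathbb Z^n}f(\cdot+z)$ on the group $\R^n/\mathbb Z^n$. By invariance, a half-open coordinate cube of side $1/m$ receives the value $m^{-n}$. Positivity gives the claim for all Riemann integrable functions.
\end{proof}

We write $I_w$ to indicate the variable, and apply $I$ componentwise to functions with values in a Euclidean space. Then $|I(f)|\le I(|f|)$.

\section{Minkowski additive maps on polytopes}\label{sec:extensions}

In this section and the next, $n\ge2$.

\subsection{The edge data of a polytope}
For a line $L$ through the origin, let $S_L=S^{n-1}\cap L^\perp$, with uniform probability measure $\sigma_L$. Consider the algebraic direct sum
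\[
\calE=\bigoplus_LL^\infty(S_L,\sigma_L),
\]
which is a vector lattice under the componentwise order. For $v\ne0$ and a bounded Borel function $f$ on $S^{n-1}$, let $[v,f]\in\calE$ be the element whose component at $L=\R v$ is $|v|f|_{S_L}$ and whose other components vanish. Put $[0,f]=0$. The group $\SO(n)$ acts on $\calE$ by $g[v,f]=[gv,f\circ g^{-1}]$.

We regard vectors as linear functions on $S^{n-1}$. For example, $\one\{a>b\}$ is the indicator function of $\{u:\langle a,u\rangle>\langle b,u\rangle\}$. For $P\in\calP^n$ define
\[
D(P)=\sum_{F}\,[a-b,\one_{N(P,F)}]\in\calE,
\]
where the sum runs over the edges $F=\conv\{a,b\}$ of $P$. The usual formula for $V_1$ in terms of external angles reads
\begin{equation}\label{eq:V1}
V_1(P)=\sum_L\int_{S_L}D(P)_L\,d\sigma_L.
\end{equation}

\begin{lemma}\label{lem:D}
\begin{enumerate}
\item $D$ is Minkowski additive, and $D(tgP+x)=t\,gD(P)$ for $t\ge0$, $g\in\SO(n)$, $x\in\R^n$.
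\item If $D(P)\ge D(Q)$, then $P=Q+R$ for some $R\in\calP^n$.
\item If $A\subset\R^n$ is finite and no three of its points are collinear, then
\[
D(\conv A)=\sum_{\{a,b\}\subset A,\ a\ne b}\Big[a-b,\prod_{c\in A\setminus\{a,b\}}\one\{a>c\}\Big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For almost all $u\in S_L$, the face $F(P,u)$ is a point or a segment parallel to $L$, and $D(P)_L(u)$ is its length. Since $F(P+Q,u)=F(P,u)+F(Q,u)$, this gives (1). It also gives (3), because for almost all $u\perp a-b$ we have $\langle a-c,u\rangle\ne0$ for every $c\in A\setminus\{a,b\}$.

Part (2) is Shephard's criterion for summands. The function $h=h_P-h_Q$ is linear on each cone of the normal fan of $P+Q$. Across an $(n-1)$-dimensional cone contained in $L^\perp$, its normal derivative jumps by the value of $D(P)_L-D(Q)_L$ on that cone, which is non-negative. Hence $h$ is convex along every line that misses the cones of dimension at most $n-2$, and by continuity along all lines. Thus $h$ is the support function of a polytope $R$.
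\end{proof}

\begin{lemma}\label{lem:positive}
If $\varphi:\calP^n\to[0,\infty)$ is Minkowski additive, then $\varphi=\lambda\circ D$ for a positive linear functional $\lambda$ on $\calE$.
\end{lemma}

\begin{proof}
The functions $x\mapsto\varphi(\{x\})$ and $t\mapsto\varphi(tP)$ are additive and non-negative. So the first vanishes and the second is linear. The differences $D(P)-D(Q)$ form a subspace of $\calE$. By Lemma~\ref{lem:D}, the rule $D(P)-D(Q)\mapsto\varphi(P)-\varphi(Q)$ is a well defined positive linear functional on it. Since $D(\conv\{0,v\})=[v,1]$, every element of $\calE$ is dominated by $D(Z)$ for a sum of segments $Z$. Now apply the extension theorem.
\end{proof}

\subsection{Extensions}
To treat Theorems~\ref{B} and~\ref{C} together, we fix a Euclidean space $E$ with a continuous orthogonal representation of $\SO(n)$, an $\SO(n)$-invariant map $\varphi:\calP^n\to\R$, and an $\SO(n)$-equivariant map $\psi:\calP^n\to E$. For Theorem~\ref{B} one may take $E=0$.

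\begin{definition}
An \emph{extension} of $(\varphi,\psi)$ is a linear map $\mu=(\mu^0,\mu^1):\calE\to\R\oplus E$ such that $\mu\circ D=(\varphi,\psi)$ and $|\mu^1(\xi)|\le\mu^0(\xi)$ for all $\xi\ge0$. The set of all extensions is denoted by $\calM$.
\end{definition}

Let $c$ be the value of $\varphi$ on the unit segments $\conv\{0,v\}$, $|v|=1$. Every $\mu\in\calM$ satisfies
\begin{equation}\label{eq:bounds}
|\mu(\xi)|\le2\mu^0(|\xi|),\qquad\mu^0[v,1]=c|v|,\qquad|\mu[v,f]|\le2c|v|\,\|f\|_\infty.
\end{equation}
Hence the convex set $\calM$ is compact in the topology of pointwise convergence. The group $\SO(n)$ acts on it by the continuous affine maps $(g\mu)(\xi)=g\,\mu(g^{-1}\xi)$, where the action on the summand $\R$ is trivial.

\section{Averaging of extensions}\label{sec:averaging}

Throughout this section we assume that $\calM\ne\emptyset$.

\subsection{Regularity along circles}
Let $g_t$ be the rotation by the angle $t$ in a fixed $2$-plane. Fix $v\ne0$ and put $v(t)=g_tv$. Let $\Psi(r)=\vol\{w\in B:w_1<-r\}$. This function is continuous, and differentiable at $0$ with $\Psi'(0)\ne0$.

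\begin{lemma}\label{lem:BV}
Let $\mu,\mu'\in\calM$, $\nu=\mu-\mu'$, and $Q\in\calP^n$. Then $t\mapsto\nu[v(t),\Psi\circ h_Q]$ has bounded variation on $[0,2\pi]$.
\end{lemma}

\begin{proof}
Put $\lambda=2(\mu^0+\mu'^0)$. Then $\nu\circ D=0$, $|\nu(\xi)|\le\lambda(|\xi|)$, and $\lambda[z,1]=4c|z|$. Write $h=h_Q$ and let $V$ be the vertex set of $Q$. For distinct $q,q'\in V$ set
\[
\chi_q=\prod_{p\in V\setminus\{q\}}\one\{q>p\},\qquad
\chi_{qq'}=\prod_{p\in V\setminus\{q,q'\}}\one\{q>p\}.
\]
Fix $t$. For all $w$ outside a finite union of lines, the points $0$, $v(t)$ and $w+q$, $q\in V$, are distinct and no three of them are collinear. Applying $\nu$ to the formula in Lemma~\ref{lem:D}(3), we obtain
\begin{equation}\label{eq:relation}
\begin{split}
-\nu\big[v(t),\one\{h+w<0\}\big]
={}&\sum_q\nu\big[w+q,\ \chi_q\one\{v(t)<0\}\big]\\
&+\sum_q\nu\big[w+q-v(t),\ \chi_q\one\{v(t)>0\}\big]\\
&+\sum_{\{q,q'\}}\nu\big[q-q',\ \chi_{qq'}\one\{h+w>0\}\one\{h+w>v(t)\}\big].
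\end{split}
\end{equation}
We multiply by $\one_B(w)$ and apply $I_w$. All terms are bounded for $w\in B$, and the exceptional $w\in B$ form a set of Jordan measure zero, so they can be ignored.

\emph{The left hand side becomes $-\nu[v(t),\Psi\circ h]$.} Partition $B$ into finitely many nonempty Jordan measurable sets $B_j$ of diameter at most $\delta$, choose $w_j\in B_j$, and put
\[
f_\delta=\sum_j\vol(B_j)\one\{h+w_j<0\},\qquad
r_\delta=\sum_j\vol(B_j)\one\{|h+w_j|\le\delta\}.
\]
For $w\in B_j$ we have $|\one\{h+w<0\}-\one\{h+w_j<0\}|\le\one\{|h+w_j|\le\delta\}$. Moreover, $\Psi\circ h=\int_B\one\{h+w<0\}\,dw$ pointwise on $S^{n-1}$. Therefore both
\[
I_w\big(\one_B(w)\,\nu[v(t),\one\{h+w<0\}]\big)\quad\text{and}\quad\nu[v(t),\Psi\circ h]
\]
differ from $\nu[v(t),f_\delta]$ by at most $\lambda[v(t),r_\delta]$. Each value of $r_\delta$ is at most the volume of the intersection of $B$ with a slab of width $4\delta$. The claim follows as $\delta\to0$.

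\emph{The right hand side has bounded variation in $t$.} In the second sum we use the translation invariance of $I$ to replace $w$ by $w+v(t)$. Its terms become
\[
I_w\big(\nu\big[w+q,\ \one_B(w+v(t))\,\chi_q\one\{v(t)>0\}\big]\big).
\]
Now every term on the right has the form
\[
J(t)=I_w\big(\nu[z(w),\kappa(t,w,\cdot)]\big),
\]
where $z(w)$ is $w+q$ or $q-q'$, and so \emph{does not depend on $t$}. The function $\kappa$ takes values in $\{0,1\}$ and vanishes for $w$ outside $B'=(1+|v|)B$.

For fixed $w$ and $u$, the value $\kappa(t,w,u)$ depends on $t$ through at most two inequalities for functions of the form $\alpha+\beta\cos t+\gamma\sin t$. Note that $|w+v(t)|^2$ is of this form, since $|v(t)|$ is constant. Each such inequality defines an arc of the circle, so $t\mapsto\kappa(t,w,u)$ has variation at most $4$ on $[0,2\pi]$. For $0\le t_0<\dots<t_m\le2\pi$, the linearity and positivity of $I$ and $\lambda$ give
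\begin{align*}
\sum_k|J(t_k)-J(t_{k-1})|
&\le I_w\Big(\lambda\Big[z(w),\sum_k|\kappa(t_k,w,\cdot)-\kappa(t_{k-1},w,\cdot)|\Big]\Big)\\
&\le16c\int_{B'}|z(w)|\,dw.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:circle}
For every $\mu\in\calM$ there is a countable set $\Lambda\subset\R$ such that, for all $f\in C(S^{n-1})$, the function $t\mapsto\mu[v(t),f]$ is continuous at every point outside $\Lambda$.
\end{proposition}

\begin{proof}
By the Markov--Kakutani theorem, some $\mu'\in\calM$ is fixed by all $g_t$. Then $\mu'[v(t),f]=g_t\,\mu'[v,f\circ g_t]$ is continuous in $t$ for continuous $f$.

Let $X$ be the set of $f\in C(S^{n-1})$ for which $t\mapsto\mu[v(t),f]$ has one-sided limits everywhere. By \eqref{eq:bounds}, $X$ is a closed subspace. By Lemma~\ref{lem:BV}, it contains $\Psi(rh_Q)=\Psi\circ h_{rQ}$ for all $r\ge0$ and $Q\in\calP^n$. Hence it contains the uniform limit
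\[
\lim_{r\downarrow0}\frac{\Psi(rh_Q)-\Psi(0)}{r}=\Psi'(0)h_Q.
\]
Differences of support functions of polytopes are dense in $C(S^{n-1})$, so $X=C(S^{n-1})$. A function with one-sided limits has at most countably many discontinuities. Let $\Lambda$ be the union of these sets over a countable dense family of functions $f$. By \eqref{eq:bounds}, it works for all $f$.
\end{proof}

\subsection{Invariant extensions}
Given a subgroup $G\subset\SO(n)$, call $\mu\in\calM$ \emph{weakly $G$-invariant} if $(g\mu)[v,f]=\mu[v,f]$ for all $g\in G$, all $v$, and all \emph{continuous} $f$. Equivalently, $\mu[gv,f]=g\,\mu[v,f\circ g]$ for these data.

\begin{proposition}\label{prop:invariant}
There is a weakly $\SO(n)$-invariant $\mu\in\calM$.
\end{proposition}

\begin{proof}
Let $\SO(j)$ act on the first $j$ coordinates. Every extension is weakly $\SO(1)$-invariant. Let $2\le j\le n$ and assume that $\mu$ is weakly $\SO(j-1)$-invariant. Fix $v\neq0$ and $f\in C(S^{n-1})$. We claim that the bounded function
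\[
\Theta(g)=(g^{-1}\mu)[v,f]=g^{-1}\mu[gv,f\circ g^{-1}],\qquad g\in\SO(j),
\]
is continuous at Haar almost every point.

Write $v=v'+v''$ with $v'\in\R^j$ and $v''\perp\R^j$. If $v'=0$, then $gv=v$ and $\Theta$ is continuous. Otherwise, apply Proposition~\ref{prop:circle} to the circle
\[
v(t)=|v'|(\sin t\,e_{j-1}+\cos t\,e_j)+v''
\]
to obtain a countable set $\Lambda$. Every vector $gv$ can be written as $a\,v(t)$ with $a\in\SO(j-1)$ and $t\in[0,2\pi]$, and then $\langle gv,e_j\rangle=|v'|\cos t$. The distribution of $\langle gv,e_j\rangle$ has no atoms. So for almost all $g$, every such representation has $t\notin\Lambda$.

Let $g$ be such a point, let $g_m\to g$, and write $g_mv=a_mv(t_m)$. Every subsequence has a further subsequence along which $a_m\to a$ and $t_m\to t$. Then $gv=a\,v(t)$, so $t\notin\Lambda$. The invariance of $\mu$, Proposition~\ref{prop:circle} and \eqref{eq:bounds} give
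\[
\Theta(g_m)=g_m^{-1}a_m\,\mu[v(t_m),f\circ(g_m^{-1}a_m)]\longrightarrow g^{-1}a\,\mu[v(t),f\circ(g^{-1}a)]=\Theta(g)
\]
along this subsequence. This proves the claim.

Choose finitely supported probability measures $\pi_m$ on $\SO(j)$ that converge weakly to the Haar probability measure. The convex combinations $\int g^{-1}\mu\,d\pi_m(g)$ belong to $\calM$ and have a cluster point $\tilde\mu\in\calM$. The integrals of a bounded, almost everywhere continuous function with respect to $\pi_m$ converge to its Haar integral. Hence
\[
\tilde\mu[v,f]=\int_{\SO(j)}(g^{-1}\mu)[v,f]\,dg
\]
for all $v$ and all continuous $f$. By the invariance of the Haar measure, $\tilde\mu$ is weakly $\SO(j)$-invariant. The proposition follows by induction on $j$.
\end{proof}

\begin{theorem}\label{thm:representation}
If $(\varphi,\psi)$ has an extension, then $\varphi=cV_1$, and there is an $\SO(n)$-equivariant map $k:\{(L,u):u\in S_L\}\to E$ such that
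\[
\psi(P)=\sum_L\int_{S_L}k(L,u)\,D(P)_L(u)\,d\sigma_L(u).
\]
\end{theorem}

\begin{proof}
Let $\mu$ be weakly $\SO(n)$-invariant, let $|v|=1$, and put $L=\R v$. The stabilizer $H$ of $L$ acts transitively on $S_L$. The map $f\mapsto\mu^0[v,f]$ is a positive $H$-invariant functional on $C(S_L)$ of total mass $c$. By \eqref{eq:bounds} we conclude that
\begin{equation}\label{eq:density}
\mu^0[v,f]=c\int_{S_L}f\,d\sigma_L,\qquad\mu^1[v,f]=\int_{S_L}f\,k(L,\cdot)\,d\sigma_L
\end{equation}
for continuous $f$, with a bounded measurable density $k(L,\cdot)$. Averaging over $H$ changes this density only on a null set and makes it $H$-equivariant. We transport it to the other lines by rotations. Then $k$ is equivariant and \eqref{eq:density} holds for every unit vector $v$.

Let $K\subset L^\perp$ be a polyhedral cone. There are continuous functions $f_-\le\one_K\le f_+$ on $S_L$ for which $\int(f_+-f_-)\,d\sigma_L$ is arbitrarily small. Since
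\[
|\mu[v,\one_K-f_-]|\le2\mu^0[v,f_+-f_-]=2c\int_{S_L}(f_+-f_-)\,d\sigma_L,
\]
the formulas \eqref{eq:density} also hold for $f=\one_K$. Summing over the edges of $P$ and using \eqref{eq:V1} completes the proof.
\end{proof}

\section{Rigid motion invariant valuations on polytopes}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{B}]
The additive function $x\mapsto\varphi(\{x\})$ takes the same value at $x$ and $-x$, so it vanishes and $\varphi$ is translation invariant. Let $P_0$ be a point of the given open set. From $\varphi(Q)=\varphi(P_0+Q)-\varphi(P_0)$ we see that $\varphi$ is bounded from below on the polytopes in some ball $\delta B$. Thus $t\mapsto\varphi(tP)$ is linear, and
\[
\varphi(P)\ge-C\diam P\ge-CV_1(P)
\]
for some $C\ge0$ and all $P$. By Lemma~\ref{lem:positive}, the pair $(\varphi+CV_1,0)$ has an extension. Theorem~\ref{thm:representation} shows that $\varphi+CV_1$ is a multiple of $V_1$.
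\end{proof}

\begin{proposition}\label{prop:simplebounded}
Let $n\ge1$. A simple rigid motion invariant valuation $\varphi:\calP^n\to\R$ that is bounded from below on the polytopes in some ball is a multiple of $V_n$.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=1$, the function $t\mapsto\varphi([0,t])$ is additive and bounded from below near $0$, hence linear.

Let $n\ge2$ and $1\le k\le n-1$. For sufficiently small $Q\in\calP^{n-k}$, the induction hypothesis applies to the valuation $P\mapsto\varphi(P\times Q)$ on $\calP^k$. It also applies to $Q\mapsto\varphi(P_0\times Q)$, where $P_0\subset\R^k$ is a small cube. Hence $\varphi(P\times Q)=c_kV_n(P\times Q)$ for all $P$ and all small $Q$, and by dissection for all $Q$. Evaluation on the unit cube shows that $c_k=\varphi([0,1]^n)$ for every $k$.

Thus $\tilde\varphi=\varphi-\varphi([0,1]^n)V_n$ vanishes on orthogonal products, and is Minkowski additive by Lemma~\ref{lem:dissect}(3). It is bounded from below on the polytopes in a ball, so it is a multiple of $V_1$ by Theorem~\ref{B}. Since it vanishes on segments, $\tilde\varphi=0$.
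\end{proof}

The next proof combines a Steinhaus type argument as in \cite{Kn1} with averaging over the apex, which was used on the sphere in \cite{WW,Lo1,Lo2}.

\begin{proposition}\label{prop:simplemeasurable}
Let $n\ge1$ and let $\varphi:\calP^n\to\R$ be a simple rigid motion invariant valuation. If $a\mapsto\varphi(\Delta(a))$ is Lebesgue measurable on $(0,\infty)^n$, then $\varphi$ is a multiple of $V_n$.
\end{proposition}

\begin{proof}
The components $\varphi_k$ of Theorem~\ref{thm:McMullen} inherit all hypotheses. So we may assume that $\varphi$ is rational homogeneous of degree $k\le n$. The function $\Phi$ of Lemma~\ref{lem:dissect} is measurable. Choose $M$ such that $\{a\in2B:|\Phi(a)|>M\}$ has measure less than $\vol(B)/(n+1)!$.

An $n$-simplex $P\subset B$ has $(n+1)!$ flags, and $A_\calF B\subset2B$ for each of them. Hence some $x\in B$ satisfies $|\Phi(A_\calF x)|\le M$ for all $\calF$, and \eqref{eq:flag} gives $|\varphi(P)|\le(n+1)!\,M$. By homogeneity, $\Phi$ is locally bounded.

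Let $\rho$ be a smooth radial probability density with compact support. The function $G=\Phi*\rho$ is smooth and odd in each coordinate, so $G(a)=\gamma\,a_1\cdots a_n+O(|a|^{n+1})$ at the origin. Let $\dim P=n$. Integrating \eqref{eq:flag} against $m^{-n}\rho(x/m)$, for a positive integer $m$, gives
\[
\varphi(P)=\sum_\calF m^kG\big(A_\calF(0)/m\big).
\]
Let $m\to\infty$. For $k<n$ we obtain $\varphi(P)=0$. For $k=n$ we obtain $\varphi(P)=\gamma\sum_\calF\prod_jA_\calF(0)_j$, which equals $\gamma\,n!\,V_n(P)$ by \eqref{eq:flag} applied to $V_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Clearly (1) implies the other conditions. Assume (3), and let $P_0$ belong to the open set. For some $\delta>0$, this set contains $\lambda P_0+Q$ whenever $1\le\lambda\le1+\delta$ and $Q\subset\delta B$. Fix distinct rationals $\lambda_0,\dots,\lambda_n$ in this interval. By Theorem~\ref{thm:McMullen} and Lagrange interpolation, $\varphi(Q)$ is a fixed linear combination of the numbers $\varphi(\lambda_jP_0+Q)$. Hence (2) holds.

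Now assume (2) or (4). In the first case we may assume that the ball is centered at the origin and, replacing $\varphi$ by $-\varphi$, that the bound is a lower bound. We prove (1) by induction on $n$, the case $n=0$ being trivial. The restriction of $\varphi$ to polytopes in $\R^{n-1}$ satisfies the same hypothesis, so it equals $\sum_{k<n}c_kV_k$. By invariance, $\varphi-\sum_{k<n}c_kV_k$ is simple. It still satisfies the hypothesis, so it is a multiple of $V_n$ by Proposition~\ref{prop:simplebounded} or~\ref{prop:simplemeasurable}.
\end{proof}

\section{Characterization of the Steiner point map}\label{sec:steiner}

\begin{proof}[Proof of Theorem~\ref{C}]
The map $\tilde\psi=\psi-s$ is Minkowski additive, translation invariant and $\SO(n)$-equivariant. As in the proof of Theorem~\ref{B}, it satisfies $|\tilde\psi|\le CV_1$ for some $C$. By Lemma~\ref{lem:positive} there are positive functionals $\lambda_i^\pm$ on $\calE$ with $\lambda_i^\pm\circ D=CV_1\pm\langle\tilde\psi,e_i\rangle$. Then
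\[
\mu^0=\frac12\sum_i(\lambda_i^++\lambda_i^-),\qquad\mu^1=\frac12\sum_i(\lambda_i^+-\lambda_i^-)e_i
\]
define an extension of $(nCV_1,\tilde\psi)$. Let $k$ be the map given by Theorem~\ref{thm:representation}.

We claim that $k(L,u)=Au$ for a fixed matrix $A$. For $n=2$ this follows from equivariance, since $u$ determines $L$. For $n\ge3$, let $L'$ be any line orthogonal to $L$ and $u$. The rotation by $\pi$ in the plane $L+L'$ fixes $(L,u)$, so $k(L,u)\perp L+L'$. Thus $k(L,u)$ is a multiple of $u$. The factor is constant because $\SO(n)$ acts transitively on the pairs $(L,u)$.

The measure $\sum_LD(P)_L\,\sigma_L$ is a constant multiple of the first area measure of $P$, whose centroid is the origin \cite[Chapters~4 and~5]{SchBook}. Hence $\tilde\psi(P)=0$.
\end{proof}

\section{Valuations that are bounded on simplices}\label{sec:example}

Our example is a Dehn type invariant, built from the Bloch--Wigner dilogarithm and a discontinuous automorphism of $\C$. Both ingredients are familiar from the theory of scissors congruences, as is the idea of attaching dilogarithmic invariants to a simplex and a quadric; see \cite{Du,Gon}. We give a direct construction that makes the boundedness visible.

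\subsection{A bounded valuation on cones in $\R^4$}
Identify $S^2$ with $\C\cup\{\infty\}$ by $(s_1,s_2,s_3)\mapsto(s_2+is_3)/(1-s_1)$. Rotations act by M\"obius transformations, and the antipodal map is $z\mapsto-1/\bar z$. Let $\Vol(z_0,z_1,z_2,z_3)$ be the signed volume of the ideal hyperbolic tetrahedron with these vertices, that is, the Bloch--Wigner function of their cross ratio \cite{Zag}. It is bounded, alternating and M\"obius invariant, and it satisfies the five term relation
\[
\sum_{j=0}^4(-1)^j\Vol(z_0,\dots,\widehat{z_j},\dots,z_4)=0.
\]
It changes sign under the antipodal map, and it is continuous at each quadruple in which no three points coincide.

For a field automorphism $\tau$ of $\C$, put $\Vol_\tau(z_0,\dots,z_3)=\Vol(\tau z_0,\dots,\tau z_3)$. This function has the same bound, is alternating and M\"obius invariant, and satisfies the five term relation. We use real chains of alternating symbols $(z_0,\dots,z_k)$ with the usual boundary operator. Every $2$-cycle $Z$ is the boundary of a $3$-chain $Y$, for example of a cone over $Z$, and $\Vol_\tau(Z):=\Vol_\tau(Y)$ is well defined by the five term relation.

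Let $x=(x_{ab})$ be a family of points of $S^2$, indexed by the ordered pairs of distinct elements of $\{0,1,2,3\}$. For distinct $a,b,c$ put
\[
(p_1,\dots,p_6)=(x_{ab},x_{ba},x_{bc},x_{cb},x_{ca},x_{ac}),\qquad H_{abc}=\frac16\sum_{j,l\in\mathbb Z/6}(p_j,p_l,p_{l+1}).
\]
The chain $H_{abc}$ is alternating in $a,b,c$, and its boundary is the hexagon $\sum_l(p_l,p_{l+1})$. Define
\[
Z(x)=\sum_{d=0}^3(-1)^d\big(H_{abc}-(x_{da},x_{db},x_{dc})\big),
\]
where $a<b<c$ are the indices different from $d$. This is a cycle, namely the surface of a truncated tetrahedron. It is alternating under permutations of the four indices.

Now identify $\R^4$ with the quaternions, and $S^2$ with the imaginary unit quaternions. Let $v_0,\dots,v_3\in S^3$ be distinct points of an open hemisphere. Let $x_{ab}$ be the unit vector in the direction of $\operatorname{Im}(\bar v_av_b)$. Then $y_{ab}=v_ax_{ab}\bar v_a$ is the unit vector in the direction of $\operatorname{Im}(v_b\bar v_a)$. Writing $-x$ and $-y$ for the antipodal families, set
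\[
\theta_\tau(v_0,\dots,v_3)=\Vol_\tau\big(Z(x)+Z(-x)-Z(y)-Z(-y)\big).
\]
Set $\theta_\tau=0$ if two of the $v_a$ coincide. Then $\theta_\tau$ is alternating, and bounded by a constant independent of $\tau$.

\begin{lemma}\label{lem:cone}
There is a simple $\mathrm O(4)$-invariant valuation $\beta_\tau$ on polyhedral cones in $\R^4$ whose value on the cone spanned by a basis $v_0,\dots,v_3\in S^3$ is $\sign\det(v_0,\dots,v_3)\,\theta_\tau(v_0,\dots,v_3)$.
\end{lemma}

\begin{proof}
Left and right multiplication of all $v_a$ by unit quaternions rotates the families $x$ and $y$. Conjugation replaces $(x,y)$ by $(-y,-x)$. Hence $\theta_\tau(gv_0,\dots,gv_3)=\det(g)\,\theta_\tau(v_0,\dots,v_3)$ for $g\in\mathrm O(4)$. In particular, $\theta_\tau$ vanishes on linearly dependent quadruples, since these are fixed by a reflection.

Next, $\theta_\tau$ satisfies the five term relation for $v_0,\dots,v_4$ in an open hemisphere. If two of the points coincide, this follows from alternation. Otherwise the hexagons cancel in the alternating sum of the five cycles $Z(x)$, and the triangles add up to $\sum_{d=0}^4(-1)^d\,\partial(x_{da})_{a\ne d}$. The quadruple $(y_{da})_{a\ne d}$ is the image of $(x_{da})_{a\ne d}$ under the rotation $q\mapsto v_dq\bar v_d$, so the contributions of $x$ and $y$ cancel. The same applies to $-x$ and $-y$.

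The group of spherical polytopes modulo dissections is presented by the oriented simplices in open hemispheres, modulo degenerate simplices and boundaries of $4$-simplices in open hemispheres \cite[Chapter~2]{Du}. Thus $\beta_\tau$ is well defined.
\end{proof}

For $r>0$, let $K_r$ be the cone spanned by the quaternions $1+rq_a$, where
\[
q_0=(1,1,1),\quad q_1=(1,-1,-1),\quad q_2=(-1,1,-1),\quad q_3=(-1,-1,1).
\]
Any two of its unit generators have inner product $(1-r^2)/(1+3r^2)$.

\begin{lemma}\label{lem:nonzero}
If $\tau(i)=i$, then $\beta_\tau(\R^4)=0$. There is $\omega>0$ such that for every transcendental $r>0$, some $\tau$ with $\tau(i)=i$ satisfies $|\beta_\tau(K_r)|\ge\omega$.
\end{lemma}

\begin{proof}
We have
\begin{align*}
\operatorname{Im}\big((1-rq_0)(1+rq_1)\big)&=-2r\,(0,1+r,1-r),\\
\operatorname{Im}\big((1+rq_1)(1-rq_0)\big)&=-2r\,(0,1-r,1+r).
\end{align*}
So $x_{01}$, $-x_{01}$, $y_{01}$, $-y_{01}$ are the complex numbers $z$, $-z$, $i/z$, $-i/z$, where
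\[
z=-\frac{(1+r)+i(1-r)}{\sqrt{2+2r^2}}.
\]
Let $g_{ab}$ be the rotation of the tetrahedron $\conv\{q_0,\dots,q_3\}$ that takes $(q_0,q_1)$ to $(q_a,q_b)$. Then $x_{ab}=g_{ab}x_{01}$, and likewise for $-x$ and $\pm y$. The $g_{ab}$ permute $\{0,\infty,\pm1,\pm i\}$, so they are defined over $\mathbb Q(i)$ and commute with $\tau$ if $\tau(i)=i$. With $W(w)=\Vol\big(Z((g_{ab}w)_{a\neq b})\big)$, it follows that
\begin{equation}\label{eq:W}
\pm\beta_\tau(K_r)=W(w)+W(-w)-W(i/w)-W(-i/w),\qquad w=\tau(z).
\end{equation}
The antipodal map commutes with the $g_{ab}$, so $W(-1/\bar w)=-W(w)$. For $r=1$ we have $w=-1$, and \eqref{eq:W} vanishes. Since $K_1$ is an orthant, $\beta_\tau(\R^4)=16\beta_\tau(K_1)=0$.

The points $g_{ab}\infty=g_{ba}\infty=(q_a+q_b)/2$ are the vertices of a regular octahedron, and the cycle $Z((g_{ab}\infty))$ is its oriented surface. Thus $\omega:=|W(\infty)|$ is the volume of the regular ideal octahedron, and is positive. Each vertex occurs only twice among the twelve points $g_{ab}\infty$. Computing $W$ by a cone whose apex is not a vertex, we see that $W$ is continuous at $\infty$. By symmetry it is continuous at $0$, with $W(0)=-W(\infty)$. Hence the right hand side of \eqref{eq:W} tends to $4W(\infty)$ as $w\to\infty$.

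Choose a transcendental $w$ for which this expression has absolute value at least $\omega$. If $r$ is transcendental, then so is $z$, and there is an automorphism $\tau$ with $\tau(i)=i$ and $\tau(z)=w$.
\end{proof}

\subsection{The valuation on polytopes}

\begin{proof}[Proof of Theorem~\ref{D}]
For $P\in\calP^5$ put
\[
\varphi_\tau(P)=\sum_{F}V_1(F)\,\beta_\tau(N(P,F)),
\]
where $F$ runs over the edges and the orthogonal complement of $F$ is identified isometrically with $\R^4$. This is a linear function of $D(P)$. Hence $\varphi_\tau$ is Minkowski additive, and in particular a valuation. It is invariant under all isometries and homogeneous of degree $1$. Triangulating the normal cones gives $|\varphi_\tau(P)|\le C_N\diam P$ if $P$ has at most $N$ vertices. If $\tau(i)=i$, then $\varphi_\tau$ vanishes on segments by Lemma~\ref{lem:nonzero}.

Let $P_t$ be the pyramid of height $t$ over a regular $4$-simplex of inradius $1$, with apex above the center. The outer unit normals of two lateral facets have inner product $(1-t^2/4)/(1+t^2)$. So the normal cones of the five lateral edges are congruent to $K_r$, where
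\[
\frac{1-r^2}{1+3r^2}=\frac{1-t^2/4}{1+t^2}.
\]
If $t$ is transcendental, then so is $r$. The ten edges of the base have fixed length and simplicial normal cones, so their contribution is bounded by a constant $C$ independent of $t$ and $\tau$. With $\tau$ from Lemma~\ref{lem:nonzero} we get $|\varphi_\tau(P_t)|\ge5t\omega-C$, which is positive for large transcendental $t$. Fix such $t$ and $\tau$. Then $\varphi_\tau$ is nonzero, homogeneous of degree $1$, and zero on segments. Thus it is not a linear combination of the intrinsic volumes, which settles the case $n=5$.

For $n>5$, let $k\in\{2,\dots,5\}$ be the least dimension of a polytope on which $\varphi_\tau$ is nonzero. By invariance, $\varphi_\tau$ is defined on all polytopes of dimension at most $k$ in $\R^n$. Put
\[
\varphi(P)=\sum_{\dim F=k}\gamma(F,P)\,\varphi_\tau(F)=\sum_U\int_{S^{n-1}\cap U^\perp}\varphi_\tau(F(P,u))\,du,
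\]
where $\gamma(F,P)$ is the external angle at the face $F$, the second sum runs over the $k$-dimensional linear subspaces $U$, and $du$ is the uniform probability measure. For almost all $u\perp U$, the face $F(P,u)$ lies in a translate of $U$. So the second expression shows that $\varphi$ is Minkowski additive. The first shows that it is rigid motion invariant, homogeneous of degree $1$, and bounded as required. It agrees with $\varphi_\tau$ in dimensions at most $k$, so it is nonzero and vanishes on segments.
\end{proof}

\end{document}
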